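\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage{parskip}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}

\newcommand{\cW}{{\mathcal W}}
\newcommand{\Hom}{\operatorname{Hom}\nolimits}
\newcommand{\Ext}{\operatorname{Ext}\nolimits}
\newcommand{\soc}{\operatorname{soc}\nolimits}
\newcommand{\ua}{\underline a}

\begin{document}

\title{The indecomposable modules of biserial algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the finite dimensional indecomposable modules of an arbitrary biserial algebra over an algebraically closed field. Apart from finitely many projective modules, they correspond to those string and band modules of an associated string algebra whose words avoid an explicit family of zigzags. It follows that a biserial algebra of polynomial growth is domestic and that every module over a biserial algebra is multiserial.
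\end{abstract}
\maketitle

\section{Introduction}

By Drozd's theorem \cite{D}, a finite dimensional algebra over an algebraically closed field is tame or wild, and only in the first case can one expect a list of the indecomposable modules. Tameness does not by itself produce such a list.

An algebra is \emph{biserial} if the radical of every indecomposable projective left or right module is a sum of at most two uniserial modules whose intersection is simple or zero \cite{F}. For the special biserial algebras of \cite{SW} the list is known. The non-projective indecomposable modules are the string and band modules \cite{GP,R1,WW,BR}. This covers the biserial algebras of finite representation type \cite{SW} and the standard self-injective ones \cite{PS}. In general, however, a biserial algebra is not special. Vila-Freyer and Crawley-Boevey described all biserial algebras by quivers and relations \cite{VC}, and Crawley-Boevey proved that they are tame by degenerating them to special biserial algebras \cite{CB}. That argument does not determine the modules and, to our knowledge, their classification has remained open.

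Green and Schroll have studied how much of the special biserial theory holds without string combinatorics. They kept the special relations and allowed more than two arrows at a vertex. They showed that the modules over the resulting algebras are multiserial \cite{GS1} and that the algebras are quotients of symmetric algebras of the same kind \cite{GS2}. These algebras are mostly wild. Here we keep the bound of two arrows and remove the word `special', and we obtain a complete classification.

In a biserial algebra, a zero relation $za=0$ of a special biserial algebra may be replaced by $z(a-\omega b)=0$, where $\omega\ne0$ is a scalar and $b$ is a path parallel to $a$. Let $y$ be the arrow which continues $b$. Our main result, Theorem~\ref{main}, says that each such relation removes from the list exactly the strings and bands containing one of the zigzags
\[ z\,(ba^{-1})^k\,b\,y,\qquad k\ge 0. \]
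The remaining strings and bands give a complete and irredundant list, and the modules are given by explicit matrices.

We use the functorial filtrations of Gelfand--Ponomarev and Ringel \cite{GP,R1}. The new difficulty is that images have to be taken under $a$, but preimages under $a-\omega b$. As a result, the subquotients of the filtrations are no longer constant along a word. We show that their behaviour is governed by comparison with the periodic words $(ba^{-1})^\infty$ and $(b^{-1}a)^\infty$. Section 3 contains the combinatorics. In Section 4 we attach to every module a representation of a union of lines and cycles, and in Section 5 we attach a module to such a representation. Section 6 shows that these constructions are mutually inverse. In Section 7 we deduce the classification and its consequences.

\section{Preliminaries}

Let $K$ be a field, $Q$ a finite quiver and $J$ the arrow ideal of $KQ$. A path $p$ goes from $\mathfrak s(p)$ to $\mathfrak t(p)$. Paths and linear maps are composed from left to right, and modules are finite dimensional right modules.

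A \emph{bisection} of $Q$ gives each arrow an initial sign and a terminal sign. Distinct arrows with the same start must have distinct initial signs, and distinct arrows with the same end must have distinct terminal signs. A path is \emph{good} if the terminal sign of each of its arrows is the initial sign of the next one. Otherwise it is \emph{bad}.

\begin{theorem}[{\cite[Corollary 3]{VC}}]\label{structure}
Every basic biserial algebra over an algebraically closed field is of the form $A=KQ/I$, where $Q$ has a bisection and $I$ is an admissible ideal containing an element $z(a-d_a)$ for each bad path $za$ of length $2$. Here either $d_a=0$, or $d_a=\omega b$ with $\omega\in K^\times$ and $b$ a non-trivial path such that $zb$ is good, $\mathfrak t(b)=\mathfrak t(a)$, and the last arrow of $b$ is not $a$. Moreover, if $d_a=\omega a_1$ and $d_{a_1}=\omega_1a$ for arrows $a,a_1$, then $\omega\omega_1\ne1$.
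\end{theorem}

We fix an algebra $A=KQ/I$ of this form, over any field $K$. In the spirit of \cite{WW,GS2}, we first close up the good paths into cycles. Match the unused pairs (vertex, initial sign) with the unused pairs (vertex, terminal sign), add one arrow for each match, and put the new arrows into $I$. From now on $Q$ and $I$ denote the enlarged quiver and ideal.

Exactly two arrows now start, and exactly two end, at each vertex. For an arrow $a$, let $\bar a$ be the other arrow starting at $\mathfrak s(a)$ and $\ua$ the other arrow ending at $\mathfrak t(a)$. Let $\sigma$ be the permutation of the arrows for which $a\sigma(a)$ is good. Set
\[ z_a=\sigma^{-1}(\bar a),\qquad y_a=\sigma(\ua), \]
so that $z_aa$ and $ay_a$ are bad.

We call $a$ \emph{deformed} if $d_a$ is defined and does not lie in $I$. We then write $d_a=\omega_ab(a)$ and $\hat a=a-\omega_ab(a)$. For all other arrows we set $\omega_a=0$ and $\hat a=a$. When the deformed arrow $a$ is understood, we write $\omega=\omega_a$ and $b=b(a)=b_1\cdots b_t$. The following conditions hold.
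\begin{enumerate}
\item[(B1)] The path $b(a)$ is good, $b_1=\bar a$ and $b_t=\ua$.
\item[(B2)] If $b(a)=\bar a$ and $b(\bar a)=a$, then $\omega_a\omega_{\bar a}\neq1$. Such arrows $a,\bar a$ are called \emph{twins}.
\item[(B3)] No path $b(a)$ has a subpath $z_xb(x)y_x$ with $x$ deformed.
\end{enumerate}
Condition (B3) holds because $z_xb(x)y_x\in I$ by part (1) of the next lemma, whose proof does not use (B3).

Until Section 7, a \emph{module} is a finite dimensional $KQ$-module annihilated by a power of $J$ and by all the elements $z_a\hat a$. Every $A$-module is a module in this sense. For a path $p=x_1\cdots x_n$ we write $\hat p=\hat x_1\cdots\hat x_n$.

\begin{lemma}\label{basic} Let $M$ be a module.
\begin{enumerate}
\item We have $Ma\cap M\ua\subseteq\soc M$. In particular, $Mz_aa\subseteq\soc M$.
\item If $p=x_1\cdots x_n$ is good, then $\hat p$ acts on $M$ as $x_1\cdots x_{n-1}\hat x_n$.
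\item Let $a$ be deformed and $\lambda=\omega_a\omega_{\ua}$. Then on $M$ we have
\begin{equation}\label{key} ua=\hat a+\omega\hat b\,v, \end{equation}
where
\[
(u,v)=\begin{cases}
(1-\lambda c,\,1)&\text{if $b=\bar a$ and $\bar a$ is deformed, with $b(\bar a)=ca$,}\\
(1,\,1+\lambda\hat c)&\text{if $t\ge2$ and $b(\ua)=a$, with $c=b_2\cdots b_t$,}\\
(1,1)&\text{otherwise.}
\end{cases}
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By (B2), the elements $\hat x$ span $J/J^2$. An element $m\in Ma\cap M\ua$ is annihilated by all of them. Hence $mJ=mJ^2$, and so $mJ=0$.

(2) This follows from the relations $\underline x\,\widehat{\sigma(x)}=0$ and (B1).

(3) If $\ua$ is not deformed, then $\hat b=b$ by (2). Otherwise
\[ \hat b=b-\omega_{\ua}\,b_1\cdots b_{t-1}b(\ua). \]
For $t=1$ this is the first case. For $t\geq 2$, the arrow $b_{t-1}$ and the first arrow of $b(\ua)$ form a bad path. By (1) we then have $\hat b=b$ unless $b(\ua)=a$. If $b(\ua)=a$, then $b_t=b_1$ and $b_1\cdots b_{t-1}a=\omega bc$. Thus $\hat b=b-\lambda bc$ and $MbcJ=0$. In the same way $\hat b\hat c=bc-\lambda bc^2=bc$. Hence $b=\hat b(1+\lambda\hat c)$.
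\end{proof}

\section{Admissible words}

A \emph{letter} is an arrow (a direct letter) or the formal inverse of an arrow. For each arrow $a$, let $\cW(a)$ be the following set of finite and right infinite words starting at $\mathfrak s(a)$. A word in $\cW(a)$ is the empty word $1_a$, or $aC$ with $C\in\cW(\sigma(a))$, or $z^{-1}C$ with $z=z_a$ and $C\in\cW(\bar z)$. We order $\cW(a)$ lexicographically by
\[ z_a^{-1}\cdots\ <\ 1_a\ <\ a\cdots. \]

For a deformed arrow $a$, set
\[ U_a=(ba^{-1})^\infty\in\cW(\bar a),\qquad W_a=(b^{-1}a)^\infty\in\cW(\sigma(a)). \]
Any condition which mentions $U_a$ or $W_a$ is understood to include that $a$ is deformed. We have
\begin{equation}\label{fix}
U<U_a\iff U<ba^{-1}U,\qquad W<W_a\iff W<b^{-1}aW,
\end{equation}
and likewise with $=$ or $>$ in place of $<$. Comparing the patterns of direct and inverse letters gives
\begin{equation}\label{twin}
a^{-1}U_a\ge W_{\ua},\qquad aW_a\le U_{\bar a}
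\end{equation}
whenever both sides are defined, with equality exactly for twins.

We define an infinite quiver $\Omega$, whose vertices and arrows we call nodes and links. A \emph{node} at $\mathfrak s(a)$ is an unordered pair $\{U,C\}$ with $U\in\cW(\bar a)$ and $C\in\cW(a)$. For each $U\in\cW(\bar a)$ and $W\in\cW(\sigma(a))$ there is a \emph{link}
\[ (a,U,W)\colon\ \{U,aW\}\longrightarrow\{a^{-1}U,W\}. \]
Thus a node is a position in a two-sided word. Every component of $\Omega$ is a finite or infinite line or, if the word is periodic, a cycle. We use the following terms.
\begin{itemize}
\item The nodes $\{U,C\}$ with $U>U_a$ and $C<aW_a$ are \emph{blocked}. So are the nodes $\{D,W\}$ with $D>a^{-1}U_a$ and $W<W_a$.
\item A node $\{U,C\}$ is \emph{plain for $a$} if $U\ge U_a$ and $C\ge aW_a$. A link $(a,U,W)$ is \emph{plain} if its source is plain for $a$.
\item A link $(a,U,W)$ has \emph{Type 1} if $U=U_a$ and $W<W_a$. It has \emph{Type 2} if $U>U_a$ and $W=W_a$.
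\end{itemize}

\begin{lemma}\label{run}
Let $a$ be deformed. The path of links from $\{bD,C\}$ to $\{D,b^{-1}C\}$ has no link of Type 1 if $D\ge a^{-1}U_a$, and no link of Type 2 if $C\le aW_a$.
\end{lemma}

\begin{proof}
If $(b_j,U,W)$ has Type 1, then $W$ begins with an inverse letter. So $j=t$ and $D=W<W_{\ua}$, and \eqref{twin} gives $D<a^{-1}U_a$. If it has Type 2, then $U$ begins with a direct letter. So $j=1$ and $C=U>U_{\bar a}\ge aW_a$.
\end{proof}

A representation $V$ of $\Omega$ of finite total dimension is \emph{admissible} if it satisfies the following conditions.
\begin{enumerate}
\item[(A1)] $V$ vanishes at blocked nodes and on oriented cycles.
\item[(A2)] The map $V_e$ is injective if the link $e$ has Type 1, surjective if $e$ has Type 2, and bijective otherwise.
\item[(A3)] For each deformed $a$, the map $V_a-\omega_aV_b$ is bijective. Here $V_a$ and $V_b$ are the maps along the two paths from $\{U_a,aW_a\}$ to $\{a^{-1}U_a,W_a\}$.
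\end{enumerate}

A \emph{string} is a finite word up to inversion, with one empty string for each vertex. A \emph{band} is a primitive cyclic word containing both direct and inverse letters, up to rotation and inversion. We call a string \emph{admissible} if neither it nor its inverse has a subword
\begin{equation}\label{zigzag}
z_a\,(ba^{-1})^k\,b\,y_a,\qquad a\text{ deformed},\ b=b(a),\ k\ge0.
\end{equation}
A band is admissible if all its powers are. We now define three families of representations.

(i) Let $w$ be an admissible string. At each end of $w$ we attach a \emph{tail}, read outwards, which depends on $w$ read from that end. The tail is
\[
\begin{cases}
a^{-1}U_a&\text{if $w$ begins with $(b^{-1}a)^kb^{-1}z_a^{-1}$ for some $k\geq 0$,}\\
aW_a&\text{if $w$ begins with $(ba^{-1})^kby_a$ or equals $(ba^{-1})^kb$ for some $k\ge0$,}\\
\text{empty}&\text{otherwise.}
\end{cases}
\]
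The extended word is a line in $\Omega$. Let $V(w)$ be the interval representation supported on the nodes of $w$.

(ii) Let $w$ be an admissible band and $X$ a finite dimensional indecomposable $K[T,T^{-1}]$-module. Fix an orientation of $w$. Let $V(w,X)$ be the representation of the cycle of $w$ with bijective maps and monodromy $X$. We omit the pairs $(w,X)$ which violate (A3). These are given by $w=ba^{-1}$ with $V_aV_b^{-1}$ a Jordan block of eigenvalue $\omega_a$.

(iii) For $a$ deformed and $k\ge0$, take $w=(ba^{-1})^kb$ with the tail $a^{-1}U_a$ after its last letter and no other tail. Let $V(a,k)$ be the interval representation supported on the nodes of $w$. It takes the place of the omitted Jordan block of size $k+1$.

\begin{proposition}\label{list}
The representations {\rm(i)}, {\rm(ii)} and {\rm(iii)} form a complete and irredundant list of the indecomposable admissible representations.
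\end{proposition}

\begin{proof}
A cycle has no links of Type 1 or 2, and it has a blocked node exactly when its word contains \eqref{zigzag}. This gives (ii).

An indecomposable representation of a line is an interval. Let $w$ be its string. At either end, let $R$ be the word read inwards, and call the word read outwards the tail. Conditions (A1) and (A2) imply the following at both ends:
\begin{enumerate}
\item[(T)] The tail is $a^{-1}U_a$ if $R<W_a$, it is $aW_a$ if $R>U_a$, and it is empty otherwise.
\end{enumerate}
Conversely, (T) at both ends implies (A2).

We have $R=wE$, where $E$ is the other tail. The inequality $R<W_a$ means that $R$ is $(b^{-1}a)^kb^{-1}$ followed by nothing or by $z_a^{-1}\cdots$. Suppose that $w$ is a proper prefix of $(b^{-1}a)^kb^{-1}$. Then $E$ is non-empty, hence infinite, and so it contains the consecutive inverse letters $b_1^{-1}z_a^{-1}$. Therefore $E=xW_x$ for some $x$. The direct letter $x$ can only be $a$, so $R=W_a$, a contradiction. The inequality $R>U_a$ is treated in the same way.

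It follows that (T) has exactly one solution, the one in (i), unless $w$ or $w^{-1}$ is $(ba^{-1})^kb$. In that case each end has a non-empty tail if and only if the other does not. The two solutions are those in (i) and (iii).

It remains to show, assuming (T), that $w$ contains \eqref{zigzag} if one of its nodes is blocked; the converse is clear. A blocked node lies on a subword $(ba^{-1})^kb$ of the extended word which is preceded by $z_a$ or nothing, and followed by $y_a$ or nothing. Let $Z$ be this subword together with those neighbouring letters. If $Z$ lies in $w$, then (T) shows that both neighbours are present.

Otherwise $Z$ contains the first letter $x^{\pm1}$ of a tail. This letter is a maximal directed subword of the extended word, and by (T) the adjacent maximal directed subword on its inner side contains $b(x)$. Hence either $x=a$, or $b=x$ and $b(x)=a$. In both cases the tail continues the zigzag of $Z$ for ever, which is impossible.
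\end{proof}

\section{Filtrations}

Let $M$ be a module. For a finite word $E$ and a subspace $X$ at its end vertex, define $E(X)$ by $1_a(X)=X$ and
\[ (x^{-1}E)(X)=E(X)x,\qquad (aE)(X)=\{m\in Me_{\mathfrak s(a)}\mid m\hat a\in E(X)\}. \]
If $z_c^{-1}$ and $c$ are the letters which may follow $E$, set $E^-=E(Mz_c)$ and $E^+=E(\ker\hat c)$. For an infinite word $C$, set $C^-=\bigcup E(0)$ and $C^+=\bigcap E(M)$, where $E$ runs over the finite prefixes of $C$. Since $M$ is finite dimensional, for every word $C$ the space $(x^{-1}C)^\pm$ is $C^\pm x$, and $(aC)^\pm$ is the preimage of $C^\pm$ under $\hat a$.

The relation $z_c\hat c=0$ gives
\[ E(0)=(Ez_c^{-1})(0)\subseteq(Ez_c^{-1})(M)=E^-\subseteq E^+=(Ec)(0)\subseteq(Ec)(M)=E(M). \]
As in \cite{R1,BR}, it follows that $C^+\subseteq D^-$ for $C<D$ in $\cW(a)$. Choosing letters one at a time, we also see that each non-zero $m\in Me_{\mathfrak s(a)}$ lies in $C^+\setminus C^-$ for a unique $C\in\cW(a)$. We call $C$ the \emph{value} of $m$ in $\cW(a)$. Only finitely many values occur. As $J$ acts nilpotently, no value is an infinite word of direct letters only or of inverse letters only.

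Consider the elements $u$ and $v$ of \eqref{key}, and suppose that the cycle $c$ occurring there is non-trivial. Prefixing inverse letters lowers a value, and prefixing direct letters raises it. So $c$ strictly lowers values in $\cW(\bar a)$ in the first case, and $\hat c$ strictly lowers values in $\cW(y_a)$ in the second. Hence $u$ and $v$ preserve these respective filtrations and act as the identity on their factors. The only exception is that $u$ is the non-zero scalar $1-\lambda$ for twins.

\begin{lemma}\label{compare} Let $a$ be deformed.
\begin{enumerate}
\item Let $W\ge W_a$. Then $(aW)^+$ is the preimage of $W^+$ under $a$. The space $(aW)^-$ is contained in the preimage of $W^-$ under $a$, with equality if $W>W_a$.
\item Let $U\le U_a$. Then $U^-\hat a=(a^{-1}U)^-$ and $U^+\hat a\subseteq(a^{-1}U)^+$, with equality if $U<U_a$.
\item Let $S=(aW_a)^-$. Then $Sa=Sb=W_a^-\subseteq\soc M$. Moreover, $S\subseteq U_a^+$ and $W_a^-\subseteq(a^{-1}U_a)^+$.
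\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $m$ have value $C\in\cW(a)$. Then $ma=m\hat a+\omega mb$ and $mb\in(b^{-1}C)^+$. If $C=aW$ with $W>W_a$, then $b^{-1}C<W$ by \eqref{fix}, so $ma$ has value $W$. If $C=aW_a$, then $ma\in W_a^+$. If $C<aW_a$, then $ma\in W_a^-$. This proves (1).

(2) If $U<U_a$, then $U^+\subseteq(ba^{-1}U)^-$ by \eqref{fix}, so $U^+\hat b\subseteq(a^{-1}U)^-$. By \eqref{key}, $\hat a$ maps $U^+$ into $(a^{-1}U)^+$, and it does so surjectively modulo $(a^{-1}U)^-$. Induction along the finite filtration gives the stated equalities. The inclusion for $U=U_a$ follows from \eqref{key} and $U_a^+\hat b\subseteq(a^{-1}U_a)^+$.

(3) We have $Sb=(b^{-1}aW_a)^-=W_a^-$. By \eqref{fix},
\begin{equation}\label{lower} C^+\hat a\subseteq(b^{-1}C)^-\quad\text{for }C<aW_a. \end{equation}
So $a$ and $\omega b$ induce the same surjections from the factors of $S$ to those of $W_a^-$. Hence $Sa=W_a^-$, and this space lies in the socle by Lemma~\ref{basic}.

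If $S\neq0$, let $U$ be the largest value in $\cW(\bar a)$ of an element of $S$. Both $Sua$ and $S\hat a\subseteq Sa$ lie in $(a^{-1}U)^+$. By \eqref{key}, so does $S\hat b$. Thus $U\le ba^{-1}U$, that is, $U\le U_a$. This gives $S\subseteq U_a^+$, and applying $a$ gives the last inclusion.
\end{proof}

For a node $i=\{C,D\}$, set
\[ M_i^+=C^+\cap D^+,\qquad M_i^-=(C^-\cap D^+)+(C^+\cap D^-). \]
For a link $e=(a,U,W)$, set $\theta_e=a$ if $e$ is plain, $\theta_e=0$ if $U>U_a$ and $W<W_a$, and $\theta_e=\hat a$ otherwise. In the second case both ends of $e$ are blocked. By Lemma~\ref{compare}, $\theta_e$ maps $U^\epsilon\cap(aW)^\delta$ into $(a^{-1}U)^\epsilon\cap W^\delta$ for all signs $\epsilon,\delta$. We therefore obtain representations $M^-\subseteq M^+$ of $\Omega$, and an additive functor
\[ G(M)=M^+/M^-. \]
Two filtrations of a vector space have a common splitting. So any linear sections $G(M)_i\to M_i^+$ add up to an isomorphism of vector spaces $\bigoplus_iG(M)_i\to M$. In particular, $G$ reflects isomorphisms.

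\begin{proposition}\label{G}
For every module $M$, the representation $V=G(M)$ is admissible.
\end{proposition}

\begin{proof}
Condition (A1) follows from Lemma~\ref{compare}(3) and the nilpotency of $J$.

For pairs of subspaces $X=(X^-\subseteq X^+)$ and $Y=(Y^-\subseteq Y^+)$, write
\[ [X,Y]=(X^+\cap Y^+)/\big((X^-\cap Y^+)+(X^+\cap Y^-)\big). \]
A linear map $\theta$ induces an isomorphism $[X,Y\theta^{-1}]\to[X\theta,Y]$. Enlarging $X^+$ induces an injection, and enlarging $Y^-$ induces a surjection.

Consider a link $(a,U,W)$. If $a$ is not deformed, its map is therefore bijective. Let $a$ be deformed. By Lemma~\ref{compare}, $a$ induces a bijection if $W>W_a$ and a surjection if $W=W_a$. Similarly, $\hat a$ induces a bijection if $U<U_a$ and an injection if $U=U_a$. At $(a,U_a,W_a)$ both induced maps exist, so both are bijective. This proves (A2).

On the cycle in (A3), $V_a$ is induced by $a$. By \eqref{twin}, $V_b$ is induced by $b$ if $a$ is a twin and by $\hat b$ otherwise. In both cases $V_a-\omega V_b$ is induced by $\hat a$; in the second case this follows from \eqref{key}. So it is bijective.
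\end{proof}

\section{Modules defined by words}

Let $V$ be admissible and set $N(V)=\bigoplus_iV_i$, with each node placed at its vertex of $Q$. Let $a'$ be the sum of the maps $V_e$ over all links $e=(a,U,W)$. For a path $p$, let $p'$ be the corresponding product. The operators $a'$ define the usual string or band module, and we now correct them.

Let $L_a$ be the projection of $N(V)$ onto the sum of those $V_i$ at $\mathfrak s(a)$ for which $i$ is not plain for $a$. Set $H_a=\omega_aL_a\,b_1'\cdots b_{t-1}'$ if $a$ is deformed, and $H_a=0$ otherwise. The operator $H_aH_{\ua}$ is nilpotent by (A1), except for twins, where it is $\omega_a\omega_{\bar a}$ times a projection. By (B2), we may therefore let $a$ act on $N(V)$ by
\begin{equation}\label{action}
a=(1-H_aH_{\ua})^{-1}(a'+\omega_aL_ab').
\end{equation}
These operators are the unique solution of the equations $a=a'+H_a\ua$.

\begin{lemma}\label{module} Let $N=N(V)$.
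\begin{enumerate}
\item $N$ is a module. For $n\in V_i$, we have $na=na'$ if $i$ is plain for $a$, and $n\hat a=na'$ otherwise.
\item Let $M$ be a module and $\phi\colon N\to M$ a linear map which respects vertices. Suppose that for all $a$ and all $n\in V_i$ we have $\phi(n)a=\phi(na')$ if $i$ is plain for $a$, and $\phi(n)\hat a=\phi(na')$ otherwise. Then $\phi$ is a homomorphism.
\item Let $p$ be a good path of length at least $2$. On $V_i$, the path $p$ acts as $\mu p'$ plus a linear combination of operators $q'$, where $q$ is a longer good path which begins with $p$ and has the same last arrow. Here $\mu\in K^\times$, and $\mu=1$ unless that arrow is a twin.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $B$ be the sum of those $V_i$ for which both words of $i$ begin with inverse letters. A node $\{U,C\}$ which is neither blocked nor plain for a deformed arrow $a$ has $U\le U_a$. Hence $L_ab'$ has image in $B$. Since
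\[ a-a'=(1-H_aH_{\ua})^{-1}(H_a\ua'+H_aH_{\ua}a'), \]
the operator $a-a'$ also has image in $B$. For $n\in B$ we have $na=0$ unless $b(a)=\bar a$, in which case $na=\omega_an\bar a$. So $BJ=0$ by (B2).

It follows that a path $x_1\cdots x_r$ acts as $x_1'\cdots x_{r-1}'x_r$. Thus $J$ acts nilpotently and $a=a'+\omega_aL_ab$, which gives the stated formulas. The image of $z_a$ lies in the sum of those $V_i$ whose word in $\cW(a)$ begins with $z_a^{-1}$. There $\hat a=a'=0$. Hence $z_a\hat a=0$.

(2) Let $\Delta_a(n)=\phi(n)a-\phi(na)$, and let $M'$ be the submodule generated by the images of all the $\Delta_a$. By hypothesis, $\Delta_a=0$ if $a$ is not deformed. Otherwise
\[ \Delta_a=\omega L_a\sum_{j=1}^t b_1\cdots b_{j-1}\,\Delta_{b_j}\,b_{j+1}\cdots b_t. \]
Modulo $M'J$ this reads $\Delta_a=\tilde H_a\Delta_{\ua}$, with $\tilde H_a=\omega L_ab_1\cdots b_{t-1}$. The projections preserve $B$, so $\tilde H_a\tilde H_{\ua}$ is again nilpotent except for twins. Thus $1-\tilde H_a\tilde H_{\ua}$ is invertible. Hence $M'=M'J$, and so $M'=0$.

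(3) Write $p=ra$, so that $p$ acts as $r'a$. The image of $r'$ is annihilated by $\bar a'$. Hence $p$ acts as $p'$ unless $b(a)=\bar a$ and $\bar a$ is deformed. In that case write $b(\bar a)=ca$. Then $H_aH_{\bar a}=\omega_a\omega_{\bar a}L_aL_{\bar a}c'$, and the images of all the $r'(c')^k$ are annihilated by $b'$. Expanding \eqref{action} gives the result.
\end{proof}

\begin{proposition}\label{N}
For every admissible $V$ we have $V_i\subseteq N(V)_i^+$, and these inclusions induce an isomorphism $V\cong G(N(V))$.
\end{proposition}

\begin{proof}
For $C\in\cW(a)$, let $F_{\le C}$ be the sum of those $V_i$ whose word in $\cW(a)$ is at most $C$. Define $F_{<C}$ similarly. We prove two statements.
\begin{enumerate}
\item[(a)] The operator $a$ maps $F_{\le U}$ into $F_{\le a^{-1}U}$ and is surjective on the factors.
\item[(b)] The operator $\hat a$ annihilates $F_{\le1_a}$, maps $F_{\le aW}$ into $F_{\le W}$, and is injective on the factors $F_{\le aW}/F_{<aW}$.
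\end{enumerate}
They give $C^+=F_{\le C}$ and $C^-=F_{<C}$ for finite $C$, by induction on the length. The same then holds for all $C$, because the longest common prefix of two distinct words lies weakly between them. The proposition then follows from Lemma~\ref{module}(1). If $a$ is not deformed, (a) and (b) follow at once from (A2). So let $a$ be deformed.

(a) The operator $H_aH_{\ua}$ is zero if $b(a)$ and $b(\ua)$ both have length at least $2$. Otherwise, up to scalars and projections, it fixes the word in $\cW(\bar a)$, or prefixes inverse letters to it, or removes direct letters from its start. So it preserves the filtration, and we may replace $a$ by $a'+\omega L_ab'$.

The second summand is non-zero only at nodes with $U=bD\le U_a$. There $D\le a^{-1}U$ by \eqref{fix}, with equality only for $U=U_a$. So for $U\ne U_a$ the map on factors is $a'$, which is surjective by (A2).

Let $U=U_a$. The nodes $\{a^{-1}U_a,W\}$ with $W\geq W_a$ are covered by $a'$ from plain nodes. If $W<W_a$, then $W=b^{-1}C$ with $C<aW_a$. By Lemma~\ref{run}, $b'$ maps $V_{\{U_a,C\}}$ onto $V_{\{a^{-1}U_a,W\}}$. By \eqref{fix}, $a'$ maps it into $F_{<W}$. Surjectivity follows by induction on $W$.

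(b) We have $\hat a=a'-\omega b$ at the nodes plain for $a$, and $\hat a=a'$ elsewhere. By (a), $b$ maps $F_{\le aW}$ into $F_{\le b^{-1}aW}$. So by \eqref{fix}, $\hat a$ respects the filtrations, and for $W\ne W_a$ it induces $a'$. This map is injective by (A2).

Now let $n\in V_{\{U,aW_a\}}$ with $U\ge U_a$. We claim that $nb\equiv nb'$ modulo $F_{<W_a}$. For $t\ge2$ this follows from Lemma~\ref{module}(3). Let $b=\bar a$. The claim is clear if $\bar a$ is not deformed. For twins, the node is plain for $\bar a$ by \eqref{twin}. In the remaining case $b(\bar a)$ has length at least $2$, and $nb(\bar a)=0$ by Lemma~\ref{module}(3). This proves the claim.

The map on the factor at $W_a$ is therefore the direct sum of three maps. For $U<U_a$ it is $a'$, which is injective by (A2). For $U=U_a$ it is $V_a-\omega V_b$, which is injective by (A3). For $U=bD>U_a$ it is $a'-\omega b'$. Here $b'$ is injective by Lemma~\ref{run}, and $a^{-1}U<D$ by \eqref{fix}. So this map is triangular with injective diagonal.
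\end{proof}

\section{Lifting}

\begin{proposition}\label{ext}
If $V$ is admissible and $M$ is a module, then $\Ext^1_\Omega(V,M^-)=0$.
\end{proposition}

\begin{proof}
An \emph{error} at a link $e\colon i\to j$ is a linear map $V_i\to M_j^-$. A linear map $\eta\colon V_i\to M_i^-$ produces the error $\eta\theta_e$ at each link $e$ starting at $i$, and the error $-V_e\eta$ at each link $e$ ending at $i$. The sum of these errors is the coboundary of $\eta$. The Ext group is the direct sum of the spaces of errors modulo the coboundaries. We must show that every error is trivial in this quotient.

\emph{Step 1. An error at $(a,U,W_a)$, where $U\ge U_a$, with image in $W_a^-$ is trivial.}

Let $i=\{U,aW_a\}$ and $S=(aW_a)^-$. Then $S\subseteq M_i^-$ by Lemma~\ref{compare}(3). Take any $\eta\colon V_i\to S$. By Lemma~\ref{run}, the maps of $V$ along the path $b$ starting at $i$ are injective. So we can extend $\eta$ along this path in such a way that the errors on its links cancel. The resulting map $\eta_t$ at the end of the path can be taken with image in $W_a^-$.

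Suppose that $U>U_a$. Then $U$ is $(ba^{-1})^kb$ followed by nothing or by $y_a\cdots$. Since $Sa=W_a^-$, we can choose $\eta$ so that $\eta a$ is the given error. If $k>0$, then $\eta_t$ leaves an error of the same kind, with $k-1$ in place of $k$. If $k=0$, it leaves no error, because $W_a^-\subseteq\soc M$. So we are done by induction on $k$.

Suppose that $U=U_a$. The composite of the $\theta_e$ along $b$ is $b$ for twins and $\hat b$ otherwise. In the second case it agrees with $b$ on $S$, by \eqref{key} and because $Sa$ and $Sb$ lie in the socle. So the total coboundary is the single error
\[ \eta a-V_aV_b^{-1}\eta b=\eta\hat a+(\omega-V_aV_b^{-1})\eta b. \]
Let the given error have image in $(b^{-1}C)^+$, where $C<aW_a$. By (A3), we can choose $\eta$ with image in $C^+$ so that the last summand is this error. By \eqref{lower}, $\eta\hat a$ has image in $(b^{-1}C)^-$. Induction along the filtration completes Step 1.

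\emph{Step 2. Let $i=\{C,D\}$, let $E<C$, and let $\eta\colon V_i\to E^+\cap D^+$. Then the error which $\eta$ produces at the first link $e$ of $C$ is trivial.}

We may assume that $C$ is non-empty and that $V$ is non-zero at the source of $e$. We move $\eta$ along $C$.

If $C=x^{-1}C_1$, then $E=x^{-1}E_1$ with $E_1<C_1$. By Lemma~\ref{compare}(1) and (2), $\theta_e$ maps $E_1^+\cap(xD)^+$ onto $E^+\cap D^+$. So the same error is produced by a map into $E_1^+\cap(xD)^+$ at the source of $e$. This reduces the claim to that for the pair $(E_1,C_1)$.

Let $C=aC_1$. If $e$ is not plain and $E$ does not begin with $a$, the error is zero. Suppose that $E=aE_1$, and that $e$ is not plain or $E_1\ge W_a$. Then the error has image in $E_1^+\cap(a^{-1}D)^+$, and $V_e$ is injective. So the error is produced by a map into this space at the target of $e$. Again the claim reduces to that for $(E_1,C_1)$.

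There remains the case where $e$ is plain and $E<aW_a$. If $C_1=W_a$, the error is trivial by Step 1. If $C_1>W_a$, we replace $E$ by the larger word $aW_a<C$ and continue as above.

Each reduction shortens the common prefix of $E$ and $C$. So it is enough to show that $E$ is replaced at most once. After a replacement, $E$ is a shift of $(ab^{-1})^\infty$. No replacement occurs when $E=aW_a$. Otherwise $E$ begins with some $b_j^{-1}$, and $D$ begins with $b_{j+1}\cdots b_ta^{-1}$. A replacement then requires that $C$ begins with a deformed arrow $x$ with $z_x=b_j$ and $D\ge U_x$. This forces $b(x)$ to be a prefix of $b_{j+1}\cdots b_t$. By (B3) it is not a proper prefix. But equality gives $\underline x=b_t=\ua$, so $x=a$, although $b(x)$ is shorter than $b(a)$. Hence there is no second replacement.

\emph{Step 3.} Any error at $e=(a,U,W)$ is the sum of one with image in $(a^{-1}U)^-\cap W^+$ and one with image in $(a^{-1}U)^+\cap W^-$. By Lemma~\ref{compare}, the first is produced by a map into $U^-\cap(aW)^+$ at the source of $e$. The other error produced by this map is trivial by Step 2, and hence so is the first. The second is trivial by Step 1 if $e$ has Type 2. Otherwise $V_e$ is injective, so the second is produced by a map into $(a^{-1}U)^+\cap W^-$ at the target of $e$. Step 2 applies again.
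\end{proof}

\begin{theorem}\label{bijection}
For every admissible $V$ and every module $M$, restriction to the spaces $V_i$ gives
\[ \Hom(N(V),M)\cong\Hom_\Omega(V,M^+). \]
Moreover, $M\cong N(G(M))$. Hence the modules $N(V)$, with $V$ as in Proposition~\ref{list}, form a complete and irredundant list of the indecomposable modules.
\end{theorem}

\begin{proof}
By Proposition~\ref{N} and Lemma~\ref{module}(1), a homomorphism restricts to a morphism $V\to M^+$. Conversely, a morphism $V\to M^+$ satisfies the hypothesis of Lemma~\ref{module}(2). Indeed, if the word $C\in\cW(a)$ of a node does not begin with $a$, then $C^+\hat a=0$, and all the other required equations come from links.

By Propositions~\ref{G} and \ref{ext}, the epimorphism $M^+\to G(M)$ has a section. The corresponding homomorphism $N(G(M))\to M$ is bijective, as noted before Proposition~\ref{G}. Together with Proposition~\ref{N}, this shows that the additive functors $G$ and $N$ induce mutually inverse bijections on isomorphism classes.
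\end{proof}

\section{Quotients}

We now determine which of these modules are annihilated by $I$. Two distinct good paths are \emph{paired} if they are non-zero and proportional in $A$. Paired paths have length at least $2$, since the original ideal was admissible.

\begin{lemma}\label{paired}
Every linear relation in $A$ between non-zero good paths is a sum of relations between paired paths. If $p_1$ and $p_2$ are paired, then they have distinct first arrows and $p_1J=p_2J=0$ in $A$.
\end{lemma}

\begin{proof}
We may assume that the paths in the relation are parallel and non-trivial. For each arrow $a$, the module $aA$ is uniserial, and its radical layers are spanned by the good paths beginning with $a$. So a non-trivial relation involves both possible first arrows. Let $p_1$ and $p_2$ be the shortest paths in it with these first arrows. Then $p_1A=p_2A$.

If their last arrows were equal, one would be a proper suffix of the other, and both would be zero by nilpotency. So their last arrows are $x$ and $\underline x$ for some $x$. Now $p_2$ is a non-zero multiple of $p_1$ modulo $p_1J$, and $p_2\widehat{\sigma(x)}=0=p_1\widehat{y_x}$. Hence $p_1J=p_1J^2=0$, and likewise $p_2J=0$. The relation therefore involves only $p_1$ and $p_2$.
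\end{proof}

Let $A_0$ be the quotient of $KQ$ by the bad paths, the good paths in $I$ and the paired paths. It is a string algebra. Its strings and bands are those in which no directed subword is zero in $A$ or paired.

\begin{theorem}\label{main}
Let $A$ be a basic biserial algebra over an algebraically closed field or, more generally, an algebra over any field with a presentation as in Theorem~\ref{structure}. The following is a complete and irredundant list of the indecomposable $A$-modules.
\begin{enumerate}
\item The modules $N(V(w))$, where $w$ is a string of $A_0$ containing no zigzag \eqref{zigzag}.
\item The modules $N(V(w,X))$, where $w$ is a band of $A_0$ whose powers contain no zigzag \eqref{zigzag}, and $X$ is an indecomposable $K[T,T^{-1}]$-module. For $w=b(a)a^{-1}$, the Jordan block of size $k+1$ and eigenvalue $\omega_a$ is represented by $N(V(a,k))$ instead.
\item The projective modules $e_vA$, where $v$ is the start vertex of two paired paths.
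\end{enumerate}
The modules in {\rm(1)} and {\rm(2)} are given by \eqref{action}. They have the same dimension vectors as the corresponding string and band modules of $A_0$.
\end{theorem}

\begin{proof}
Let $N=N(V)$ be indecomposable. An arrow in $I$ is not deformed, so it acts as $a'$. Together with Lemma~\ref{module}(3), this shows the following. If a good path $p$ lies in $I$ or is paired, then it annihilates $V_i$ if and only if $p'$ does.

By Lemma~\ref{basic}(1), every path acts, uniformly on all modules, as a multiple of a good path. So by Lemma~\ref{paired}, $N$ is an $A$-module if its word is a string or band of $A_0$.

Conversely, let $N$ be an $A$-module. Its word contains no path in $I$. Suppose that it contains a path $p_1$, paired with $p_2$, starting at a node $i$. Then $p_2$ does not annihilate $V_i$, so the word also contains $p_2$ starting at $i$. By Lemmas~\ref{module}(3) and \ref{paired}, $p_1'$ and $p_2'$ are proportional on $V_i$. Hence the word is the band $p_1p_2^{-1}$ with scalar monodromy, and $\dim V_i=1$. Then $N$ is a quotient of $e_vA$ of the same dimension, where $v=\mathfrak s(p_1)$. So $N\cong e_vA$. The result now follows from Theorem~\ref{bijection}.
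\end{proof}

For example, let $A=K\langle x,y\rangle/(yx,\ xy-x^2,\ J^3)$, a non-special local algebra of the kind considered in \cite{R2}. Here $y$ is deformed with $b(y)=x$, and $A_0=K\langle x,y\rangle/(xy,yx,x^3,y^3)$. The indecomposable $A$-modules correspond to the string and band modules of $A_0$ whose words avoid $x(xy^{-1})^kx^2$ for all $k\ge1$.

We end with three consequences, all known for special biserial algebras. The first also gives a constructive proof of the main theorem of \cite{CB}.

\begin{corollary}
A biserial algebra over an algebraically closed field is tame. It is domestic if Theorem~\ref{main}(2) involves only finitely many bands, and otherwise it is not of polynomial growth.
\end{corollary}

\begin{proof}
Formula \eqref{action} makes sense for $X=K[T,T^{-1}]$. So each band gives a bimodule, free of finite rank over $K[T,T^{-1}]$, and in each dimension all but finitely many indecomposable modules come from finitely many of these bimodules. The dimension of $G(-)_i$ is constant on all but finitely many members of any one-parameter family. So distinct bands require distinct families.

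The excluded subwords form a regular language. Hence the allowed words are recognized by a finite deterministic automaton in which all states are reachable and accepting. If no state lies on two distinct simple cycles, there are only finitely many bands. Otherwise arbitrary products of two such cycles are allowed, and the number of bands of length at most $d$ grows exponentially with $d$.
\end{proof}

\begin{corollary}
The modules $N(V(w,X))$ in Theorem~\ref{main}(2) lie in homogeneous tubes. Their almost split sequences are the images of the almost split sequences of $K[T,T^{-1}]$-modules. (No claim is made about the modules $N(V(a,k))$.)
\end{corollary}

\begin{proof}
Let $V=V(w,X)$, and let $0\to V\to\tilde V\to V\to0$ come from the almost split sequence of $X$. Its image under $N$ is exact, and it does not split by Proposition~\ref{N}. Let $\phi\colon N(V)\to M$ be a map which is not a split monomorphism. By Theorem~\ref{bijection}, neither is $G(\phi)$. So $G(\phi)$ extends to $\tilde V$, and the extension lifts to $M^+$ by Proposition~\ref{ext}. On $V$, this lift differs from $\phi$ by a morphism $V\to M^-$. That morphism also extends to $\tilde V$ by Proposition~\ref{ext}. Hence $\phi$ extends to $N(\tilde V)$.
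\end{proof}

Following \cite{GS1}, a module is \emph{multiserial} if its radical is a sum of uniserial submodules, any two of which have simple or zero intersection. The next statement was proved for special biserial algebras in \cite{SW} and for special multiserial algebras in \cite{GS1}.

\begin{corollary}
Every module over a biserial algebra over an algebraically closed field is multiserial.
\end{corollary}

\begin{proof}
It suffices to treat an indecomposable module $N(V)$. By Lemma~\ref{module}(1), it is generated by the spaces $V_i$ at the sources of the support of $V$. Its radical is therefore the sum of the uniserial modules $naA$, where $a$ is an arrow and $n$ runs over bases of these spaces. Modulo the semisimple submodule $B$ from the proof of Lemma~\ref{module}, each arrow $a$ acts as $a'$. So the images of these uniserial modules in $N(V)/B$ are independent. Any two of them therefore intersect inside $B$, and so their intersection is simple or zero.
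\end{proof}

\begin{thebibliography}{GS2}

\bibitem[BR]{BR} M.~C.~R. Butler and C.~M. Ringel, \emph{Auslander--Reiten sequences with few middle terms and applications to string algebras}, Comm. Algebra 15 (1987), 145--179.

\bibitem[CB]{CB} W.~Crawley-Boevey, \emph{Tameness of biserial algebras}, Arch. Math. 65 (1995), 399--407.

\bibitem[D]{D} Yu.~A. Drozd, \emph{Tame and wild matrix problems}, Lecture Notes in Math. 832, Springer, 1980, 242--258.

\bibitem[F]{F} K.~R. Fuller, \emph{Biserial rings}, Lecture Notes in Math. 734, Springer, 1979, 64--90.

\bibitem[GP]{GP} I.~M. Gelfand and V.~A. Ponomarev, \emph{Indecomposable representations of the Lorentz group}, Russian Math. Surveys 23 (1968), 1--58.

\bibitem[GS1]{GS1} E.~L. Green and S.~Schroll, \emph{Multiserial and special multiserial algebras and their representations}, Adv. Math. 302 (2016), 1111--1136.

\bibitem[GS2]{GS2} E.~L. Green and S.~Schroll, \emph{Special multiserial algebras are quotients of symmetric special multiserial algebras}, arXiv:1601.00550.

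\bibitem[PS]{PS} Z.~Pogorza{\l}y and A.~Skowro\'nski, \emph{Selfinjective biserial standard algebras}, J. Algebra 138 (1991), 491--504.

\bibitem[R1]{R1} C.~M. Ringel, \emph{The indecomposable representations of the dihedral $2$-groups}, Math. Ann. 214 (1975), 19--34.

\bibitem[R2]{R2} C.~M. Ringel, \emph{The representation type of local algebras}, Lecture Notes in Math. 488, Springer, 1975, 282--305.

\bibitem[SW]{SW} A.~Skowro\'nski and J.~Waschb\"usch, \emph{Representation-finite biserial algebras}, J. Reine Angew. Math. 345 (1983), 172--181.

\bibitem[VC]{VC} R.~Vila-Freyer and W.~Crawley-Boevey, \emph{The structure of biserial algebras}, J. London Math. Soc. (2) 57 (1998), 41--54.

\bibitem[WW]{WW} B.~Wald and J.~Waschb\"usch, \emph{Tame biserial algebras}, J. Algebra 95 (1985), 480--500.

\end{thebibliography}

\end{document}
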